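\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[textwidth=16cm,textheight=22cm,hmarginratio=1:1]{geometry}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\Te}{\mathbb T}
\newcommand{\diff}{\,\mathrm d}
\newcommand{\imag}{\mathrm i}
\newcommand{\e}{\mathrm e}
\newcommand{\str}{\mathsf s}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\area}{area}

\begin{document}

\title{Dimension of quasicircles, large distortion, and the stretch of planar trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
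Let $D(k)$ be the maximal dimension of a $k$-quasicircle. Astala conjectured
that $D(k)=1+k^2$. Smirnov proved the estimate from above, while Ivrii and
Hedenmalm showed that equality fails for small $k$, by an amount given by a
hyperbolic zero packing density. We determine the behavior of $D(k)$ at the
other end of the range:
$D(k)=2-\str(1-k)+\mathrm o(1-k)$ as $k\to1$. The constant $\str$ is the value
of an elementary extremal problem for two interlaced trees in the plane, an
isotropic form of the low-stretch spanning tree problem. The same constant
gives the worst failure of Astala's formula over all distortions: the ratio
between $1/D(k)-1/2$ and its conjectured value increases from $1$ to $\str/2$.
We show that $2<\str\le4\sqrt2/(3\log2)=2.7203\ldots$, where the estimate from
above comes from Sierpi\'nski's space-filling curve.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Basic notation}
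The open disk with center $a$ and radius $r$ is $\D(a,r)$, and we put
$\D:=\D(0,1)$ and $\Te:=\partial\D$. Area measure $\mathrm dA$ is not
normalized. The length of an arc $e$ is $|e|$. For a sense-preserving mapping
$F$, we write $|DF|$ for the operator norm of the differential, $J_F$ for the
Jacobian, $\mu_F=\bar\partial F/\partial F$ for the Beltrami coefficient, and
$K_F=|DF|^2/J_F$ for the distortion. The parameters $k\in(0,1)$ and $K$ are
always related by
\[
K=\frac{1+k}{1-k},
\]
and a quasiconformal mapping is \emph{$k$-quasiconformal} if $K_F\le K$ almost
everywhere. We use the basic theory of such mappings as presented in
\cite{AIM}. The letters $c,C$ denote positive constants which may change from
line to line. Unless a subscript or the text says otherwise, they are absolute.

\subsection{The dimension of quasicircles}
Let $D(k)$ be the supremum of the upper Minkowski dimension of $F(\Te)$ over
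all $k$-quasiconformal mappings $F$ of the plane. By a theorem of Astala
\cite{A88}, Hausdorff dimension gives the same supremum. Astala \cite{A94}
conjectured that $D(k)=1+k^2$, and Smirnov \cite{Sm} proved that
\begin{equation}
D(k)\le1+k^2.
\label{eq-smirnov}
\end{equation}
For small $k$, the quadratic order is due to Becker and Pommerenke \cite{BP}.
Following work of Astala, Ivrii, Per\"al\"a, and Prause \cite{AIPP}, the
coefficient was identified by Ivrii \cite{Iv} and Hedenmalm \cite{Hed}:
\begin{equation}
D(k)=1+(1-\rho_{\mathbb H})k^2+\mathrm o(k^2),\qquad k\to0^+.
\label{eq-small}
\end{equation}
Here $\rho_{\mathbb H}$ is Hedenmalm's discrepancy density for hyperbolic zero
packing. He proved that $\rho_{\mathbb H}>0$, so Astala's formula is false.

These results concern perturbations of the circle. They leave open how badly
the formula fails for curves that nearly fill the plane. Gehring and
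V\"ais\"al\"a \cite{GV} showed that $D(k)\to2$ as $k\to1^-$, and
\eqref{eq-smirnov} gives $2-D(k)\ge1-k^2$. We are not aware of an earlier
determination of even the order of $2-D(k)$. The recent strict estimates for
integral means and asymptotic variance of conformal mappings \cite{BIPS},
\cite{Hed2} do not determine it. We shall find the extremal problem which
takes over the role of zero packing at $k=1$.

\subsection{Mazes and their stretch}

\begin{defn}
A \emph{maze} is a pair $T_+,T_-$ of finite polygonal trees in $\C$ which have
the same leaves $p_1,\ldots,p_n$ and no other points in common.
\end{defn}

The complement of $T_+$ in the sphere is a topological disk, and $T_-$ is drawn
in this disk with its leaves on the boundary. So we may number the leaves
cyclically in such a way that the complement of $T_+\cup T_-$ in the sphere
consists of $n$ Jordan domains $\Omega_1,\ldots,\Omega_n$, where $\Omega_j$ is
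bounded by the two arcs, one in each tree, that join $p_j$ to $p_{j+1}$. We
call these domains \emph{cells}, and let $\Omega_n$ be the unbounded one. Let
$\ell_j$ be the perimeter of $\Omega_j$. For $j<n$, let $m_j$ be its area, and
put $m=\sum_{j<n}m_j$.

Each edge of either tree splits the leaves into two sets. An edge $e$ of $T_+$
and an edge $f$ of $T_-$ together sort the leaves into four classes, and we say
that $e$ and $f$ are \emph{linked} if none of the classes is empty. Put
\begin{equation}
S:=\sum_{e,f\ \mathrm{linked}}|e|\,|f|,\qquad
H:=\frac12\sum_{j<n}m_j\log\frac m{m_j},\qquad
P:=\sum_{j\le n}\ell_j^2.
\label{eq-SHP}
\end{equation}
We call $S$ the \emph{stretch} of the maze; it does not change if edges are
subdivided. All three quantities scale like an area. If a unit square is
divided into $N^2$ equal squares, then $H=\log N$ while $P$ stays bounded. So
$H$ counts the scales which the maze resolves, and $P$ is a boundary term.

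\begin{defn}
The \emph{minimal stretch density} is
\begin{equation}
\str:=\lim_{\Lambda\to+\infty}\ \inf\frac{S+\Lambda P}{H},
\label{eq-defs}
\end{equation}
where the infimum runs over all mazes with $H>0$.
\end{defn}

In other words, $\str$ is the least limiting value of $S/H$ along mazes with
$P=\mathrm o(H)$. The definition involves only lengths and areas of polygons.

\subsection{The main results}

\begin{thm}
\label{thm-main}
The maximal dimension of a $k$-quasicircle satisfies
\[
D(k)=2-\str\,(1-k)+\mathrm o(1-k),\qquad k\to1^-.
\]
Equivalently, $K(2-D(k))\to2\str$ as $K\to+\infty$.
\end{thm}

Astala's formula would give the slope $2$.

\begin{thm}
\label{thm-bounds}
We have that
\[
2<\str\le\frac{4\sqrt2}{3\log2}=2.7203\ldots.
\]
\end{thm}

The constant $\str$ controls every distortion, not only large ones. In the area
distortion theorem \cite{A94}, a dimension $d$ is measured by $1/d-1/2$. On
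this scale, the ratio between the true and the conjectured value is
\begin{equation}
\mathcal R(k):=\frac{\frac1{D(k)}-\frac12}{\frac1{1+k^2}-\frac12}
=\frac{1+k^2}{1-k^2}\bigg(\frac2{D(k)}-1\bigg).
\label{eq-ratio}
\end{equation}

\begin{thm}
\label{thm-allk}
The function $\mathcal R$ is nondecreasing on $(0,1)$, with limit $1$ at $0$
and limit $\str/2$ at $1$. In particular,
\[
\frac{1+k^2}{1+\frac14(\str-2)(1-k^2)}\le D(k)\le1+k^2,\qquad0<k<1,
\]
and $\str$ cannot be replaced by a smaller constant.
\end{thm}

For instance, $1.75<D(0.9)\le1.81$. We do not obtain a closed formula for
$\str$, nor the value of $D(k)$ at a fixed $k$. Like $\rho_{\mathbb H}$, the
constant is characterized exactly by an extremal problem and then estimated.

\subsection{Related work and the idea of the proof}
The quantity $S$ is the version for finite trees of Guirardel's intersection
number \cite{Gui}. For a spanning tree of the square grid and its dual tree,
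linking means, up to local and boundary effects, that one edge lies on the
fundamental cycle determined by the other. So $S$ is an isotropic analogue of
the total stretch of a spanning tree. Alon, Karp, Peleg, and West \cite{AKPW}
showed that the least average stretch in the grid has logarithmic order; see
\cite{KLWR} for estimates of the constant. These results motivate our
terminology, but we do not use them.

The picture behind Theorem \ref{thm-main} is the following. Widen each edge of
a maze to a channel, whose width is $1/K$ times the total length of the edges
linked with it. The two systems of channels become the two sides of a
quasicircle. They take the area $2S/K$ away from the cells, and the area lost
per scale is the codimension. To make this rigorous we use a sharp inequality
for $\log J$ which originates with Astala, Iwaniec, Prause, and Saksman
\cite{AIPS}. Conversely, if a quasicircle has dimension close to $2$, then over
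a fixed range of scales its two sides have small area. Their inner metrics are
then close to tree metrics, and the stretch of the resulting maze is controlled
by the Dirichlet energy of the quasiconformal mapping.

\subsection{Structure of the paper}
Section \ref{sec-prelim} collects three estimates for quasiconformal mappings.
In Section \ref{sec-below} we build quasicircles from mazes, and in Section
\ref{sec-above} we extract mazes from quasicircles, first locally and then on
average over all scales. Section \ref{sec-sierp} treats the Sierpi\'nski curve.
In Section \ref{sec-final} we prove the monotonicity of $\mathcal R$ and
complete the proofs of the three theorems.

\section{Three estimates for quasiconformal mappings}
\label{sec-prelim}

\subsection{Distortion of disks}
If $F$ is a $k$-quasiconformal mapping of $\C$, then
\begin{equation}
|F(z)-F(a)|\le\e^{CK}|F(z')-F(a)|\quad\text{whenever}\quad|z-a|=|z'-a|.
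\label{eq-qs}
\end{equation}
This classical estimate follows from Schottky's theorem. Indeed, if $F_\lambda$
has Beltrami coefficient $\lambda\mu_F/k$ and $z\ne z'$, the quotient
$(F_\lambda(z)-F_\lambda(a))/(F_\lambda(z')-F_\lambda(a))$ is holomorphic in
$\lambda\in\D$, omits $0$ and $1$, and is unimodular at $\lambda=0$. A bounded
number of applications of \eqref{eq-qs} gives the doubling property
\begin{equation}
\area F(\D(a,2r))\le\e^{CK}\area F(\D(a,r)).
\label{eq-doubling}
\end{equation}

\subsection{A uniform packing bound}
The next lemma is in the spirit of \cite{A88}.

\begin{lem}
\label{lem-packing}
Let $\delta>D(k)$, and let $F$ be a $k$-quasiconformal mapping of $\C$ with
$F(\D(0,2))\subset\D(0,R)$. If the disks $\D(F(x_j),r_j)$, with $x_j$ real, are
disjoint and contained in $F(\D)$, then
$\sum_jr_j^\delta\le C_{k,\delta}R^\delta$.
\end{lem}

\begin{proof}
Otherwise there are such mappings $F_n$, with $R=1$, whose sums tend to
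infinity as fast as we please. Fix disjoint disks $\D(a_n,2\rho_n)$ with
diameters in $[0,1]$. Let $F$ fix $0$ and $1$, have the Beltrami coefficient of
$F_n((z-a_n)/\rho_n)$ on $\D(a_n,2\rho_n)$, and have coefficient zero
elsewhere. Then $F(a_n+\rho_nz)=h_n(F_n(z))$, where $h_n$ is conformal on
$F_n(\D(0,2))\subset\D$.

By compactness of normalized $k$-quasiconformal mappings, the distance from
$F(\D(a_n,\rho_n))$ to $F(\partial\D(a_n,2\rho_n))$ is at least a number
$c_n>0$ which depends only on $k$ and $n$. Koebe's theorem gives
$|h_n'|\ge c_n/4$ on $F_n(\D)$. So the images under $h_n$ of the given disks
contain disjoint disks of radii $c_nr_j/16$ centered on $F([0,1])$. If the sums
grow fast enough, the arc $F([0,1])$ has unbounded packing sums of exponent
$\delta$, and hence upper Minkowski dimension at least $\delta$. This is
impossible, as it is a M\"obius image of an arc of a $k$-quasicircle.
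\end{proof}

\subsection{The logarithm of the Jacobian}
The following estimate is a weak form of inequalities in \cite{AIPS} and
\cite{AFGKK}. We include a short proof, which follows their method.

\begin{lem}
\label{lem-logJ}
Let $G$ be a quasiconformal mapping of $\C$ which is conformal off the closure
of $B=\D(0,R)$, with $G(z)=z+\mathrm O(1/z)$ at infinity. Then, for every
measurable $E\subset B$,
\[
\int_E\log\frac1{J_G}\diff A\le\int_BK_G\diff A.
\]
\end{lem}

\begin{proof}
By the area theorem, $\int_{B\setminus E}\log J_G\diff A\le\int_BJ_G\diff A
\le\area B$. It is therefore enough to show that
\begin{equation}
\int_B\log\frac1{J_G}\diff A\le\int_B(K_G-1)\diff A.
\label{eq-logJ}
\end{equation}
Suppose first that $\mu=\mu_G$ is smooth with compact support in $B$. For
$\lambda$ in a neighborhood of the closed right half-plane, put
\[
q_\lambda:=1+\frac{\lambda|\mu|}{1-|\mu|},\qquad
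\mu_\lambda:=\frac{\lambda\mu}{(1-|\mu|)q_\lambda},
\]
and let $G_\lambda(z)=z+\mathrm O(1/z)$ have Beltrami coefficient
$\mu_\lambda$. Then $G_0$ is the identity and $G_1=G$. Since $\mu_\lambda$ is
Lipschitz, $\partial G_\lambda$ is continuous, zero-free, and holomorphic in
$\lambda$ (see \cite[Chapter 5]{AIM}). So
\[
u(\lambda):=\int_B\log\frac{|q_\lambda|^2}{|\partial G_\lambda|^2}\diff A
\]
is harmonic, with $u(0)=0$. For $\re\lambda\ge0$ we have
$1-|\mu_\lambda|^2\ge|q_\lambda|^{-2}$, and by the area theorem,
\[
u(\lambda)\ge\int_B\log\frac1{J_{G_\lambda}}\diff A
\ge\int_B(1-J_{G_\lambda})\diff A\ge0.
\]
By Harnack's inequality, $u(x)/x$ is nonincreasing for $x>0$, so that
$u(1)\le u'(0)$. The derivative of $\partial G_\lambda$ at $\lambda=0$ is the
Beurling transform of $\mu/(1-|\mu|)$. Its integral over $B$ is zero, because
the Beurling transform of $1_B$ vanishes on $B$. Hence
$u'(0)=\int_B2|\mu|(1-|\mu|)^{-1}\diff A=\int_B(K_G-1)\diff A$, and
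\eqref{eq-logJ} follows.

In general, approximate $\mu$ almost everywhere by coefficients of the above
kind, bounded by $\|\mu\|_\infty$. The differentials of the corresponding
mappings converge in $L^2(B)$. Fatou's lemma, applied to the nonnegative
functions $J-\log J$, preserves \eqref{eq-logJ} in the limit.
\end{proof}

\section{From mazes to quasicircles}
\label{sec-below}

\subsection{A parametrization with small energy}
We use a theorem of Kovalev \cite{Kov}: \emph{a bi-Lipschitz embedding of $\Te$
into $\C$ with Lipschitz constant $L$ extends to a bi-Lipschitz embedding of
$\overline\D$ with Lipschitz constant at most $CL$.} Here $C$ does not depend
on the Lipschitz constant of the inverse.

\begin{prop}
\label{prop-param}
Consider a maze with a leaf at the origin, and put $B:=\D(0,5\ell_n)$. There
are a quasiconformal mapping $\Phi$ of $\C$, conformal mappings
$\psi_j:\D\to\D$ $(j<n)$ with disjoint images and with $\psi_j(0)$ real, and a
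compact set $W\subset\Phi^{-1}(B)$ disjoint from these images, such that:
\smallskip

\noindent{\rm(a)} $\Phi^{-1}$ is conformal off $\overline B$, and
$\Phi(\D(0,2))\subset B$;
\smallskip

\noindent{\rm(b)} $\phi_j:=\Phi\circ\psi_j$ is $C\ell_j$-Lipschitz, and
$\Omega_j':=\phi_j(\D)\subset\Omega_j$;
\smallskip

\noindent{\rm(c)} $\int_W|D\Phi|^2\diff A\le2S+P$ and
$\int_{\Phi^{-1}(B)\setminus W}|D\Phi|^2\diff A\le CP$.
\smallskip

\noindent The areas of the $\Omega_j'$ can be made arbitrarily close to $m_j$.
\end{prop}

\begin{proof}
We subdivide the trees so that all edges are straight.
\medskip

\noindent{\sc Step 1}: \emph{Both trees are quotients of one disk.}
Let $Q$ be a closed disk. Divide $\partial Q$ into consecutive arcs
$\alpha_1,\beta_1,\ldots,\alpha_n,\beta_n$, where $\alpha_j$ stands for the
leaf $p_j$ and $\beta_j$ for the cell $\Omega_j$. In the interior of $\beta_j$,
choose disjoint closed subarcs, one for each edge of $T_+\cap\partial\Omega_j$
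and in the same order. Let their lengths be proportional to those of the edges,
with sum $|\beta_j|/2$, and map each subarc onto its edge at constant speed.

Every edge borders two cells, and so receives two subarcs. Join by a chord each
pair of points of these subarcs with the same image. Since we go once around a
planar tree, the chords are disjoint. They fill one band for each edge, and
what remains of $Q$ consists of one convex region for each vertex. The region
of $p_j$ contains $\alpha_j$. Collapsing chords and regions gives a Lipschitz
mapping $\phi_+^0:Q\to T_+$. We define $\phi_-^0:Q\to T_-$ in the same way,
using the same arcs $\alpha_j,\beta_j$.

The pull-backs of the Euclidean metric under $\phi_\pm^0$ have the form
$\omega_\pm^2$, where $\omega_\pm$ is the differential of arc length on each
band, and zero elsewhere. Two distinct chords cross at most once. By the area
formula, $\int_Q|\omega_+\wedge\omega_-|$ is the product measure of the set of
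pairs in $T_+\times T_-$ whose chords cross. If two edges do not border a
common cell, their chords cross precisely when the edges are linked. Hence
\begin{equation}
\int_Q|\omega_+\wedge\omega_-|\le S+\tfrac14P.
\label{eq-cross}
\end{equation}
Give $Q$ the metric $g:=\omega_+^2+\omega_-^2+\tau|\mathrm dz|^2$. As
$\tau\to0^+$, its area tends to the left-hand side of \eqref{eq-cross}. Taking
traces with respect to $g$, we see that
$|D\phi_+^0|_g^2+|D\phi_-^0|_g^2\le2$. We may thus fix $\tau>0$ so that
\begin{equation}
\int_Q\big(|D\phi_+^0|_g^2+|D\phi_-^0|_g^2\big)\diff A_g<2S+P.
\label{eq-energy}
\end{equation}

\noindent{\sc Step 2}: \emph{Thickening.}
For each vertex $v$ of $T_+\cup T_-$, fix a convex polygon $\Pi_v$ around the
origin with one short side for each edge at $v$. These sides should be
disjoint, and each should be bisected at a right angle by the ray in the
direction of its edge. For small $\eta>0$, replace $v$ by $v+\eta\Pi_v$, and
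each edge by the trapezoid between its two short sides. At a leaf, cut $\Pi_v$
in two by a segment which separates the two short sides. This gives closed
polygonal disks $N_+$ and $N_-$ which meet only along the cuts.

Map the region of $v$ onto $v+\eta\Pi_v$ (at a leaf, onto the appropriate half)
by $v+\eta\xi_v$, where $\xi_v$ is a fixed bi-Lipschitz mapping which sends the
bounding chords affinely to the short sides, in the correct cyclic order. At
$p_j$ we require that $\alpha_j$ goes to the cut, in the same way for both
trees. On the bands we interpolate bilinearly. The result is a pair of
bi-Lipschitz homeomorphisms
\[
\phi_\pm=\phi_\pm^0+\eta\,\Xi_\pm:Q\to N_\pm,
\]
where the $\Xi_\pm$ are Lipschitz and independent of $\eta$. For small $\eta$,
\eqref{eq-energy} holds for $\phi_\pm$ as well.
\medskip

\noindent{\sc Step 3}: \emph{The cells.}
The complement of $N_+\cup N_-$ consists of polygonal domains
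$\Omega_j'\subset\Omega_j$, and for $j<n$ their areas tend to $m_j$ as
$\eta\to0$. Identify the upper and lower halves of $\Te$ with $\beta_j$, at
constant speed and symmetrically. Applying $\phi_+$ on one half and $\phi_-$ on
the other, we get a bi-Lipschitz parametrization
$\phi_j:\Te\to\partial\Omega_j'$, which we may take to be counterclockwise. For
small $\eta$ it is $C\ell_j$-Lipschitz. For $j<n$ we extend it to $\D$ by
Kovalev's theorem.

For the unbounded cell, put $\phi_n(\zeta):=\ell_n\zeta$ when $|\zeta|\ge5$.
Join the points $\phi_n(\pm1)$ to $\pm5\ell_n$ by disjoint polygonal arcs in
$B\cap\Omega_n'$ of length at most $C\ell_n$. Such arcs are found by following
the boundary closely, first of the annulus and then of the slit annulus.
Parametrize them at constant speed by $\pm[1,5]$. The two halves of
$\{1\le|\zeta|\le5\}$ are bi-Lipschitz copies of $\overline\D$, so Kovalev's
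theorem extends $\phi_n$ to them with Lipschitz constant $C\ell_n$.
\medskip

\noindent{\sc Step 4}: \emph{Uniformization.}
Push the conformal structure of $g$ forward by $\phi_\pm$, and the standard
structure forward by each $\phi_j$. This defines a measurable conformal
structure on $\C$ with bounded dilatation. Let $\Phi$ be a quasiconformal
mapping which carries the standard structure to it.

The structure is preserved by the involution $\iota$ which equals
$\phi_\mp\circ\phi_\pm^{-1}$ on $N_\pm$ and sends $\phi_j(\zeta)$ to
$\phi_j(\bar\zeta)$. This is a sense-reversing, piecewise bi-Lipschitz
homeomorphism. So $\Phi^{-1}\circ\iota\circ\Phi$ is the reflection in a line,
which we take to be $\R$. The mappings $\psi_j:=\Phi^{-1}\circ\phi_j$ are then
conformal and commute with complex conjugation. After a real affine change,
$\psi_n(\zeta)=\frac12\zeta+\mathrm O(1/\zeta)$ on $|\zeta|>1$. By the
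classical estimates for such mappings, the complement of the image of $\psi_n$
lies in $\overline\D$, and $|\psi_n(\zeta)|>2$ for $|\zeta|\ge5$. This gives
$\psi_j(\D)\subset\D$ for $j<n$, as well as (a), while (b) holds by
construction. With $W:=\Phi^{-1}(N_+\cup N_-)$, (c) follows from Steps 2 and 3
and the conformal invariance of the energy.
\end{proof}

\subsection{The estimate from below on the dimension}

\begin{prop}
\label{prop-below}
For every $k\in(0,1)$, we have that $K\big(2/D(k)-1\big)\le\str$.
\end{prop}

\begin{proof}
Fix $\delta>D(k)$ and a maze, and apply Proposition \ref{prop-param}. Let
$m_j'$ be the area of $\Omega_j'$, and let $H'$ be formed from these areas as in
\eqref{eq-SHP}. We scale so that $\sum_{j<n}m_j'=1$. Then $P\ge4\pi$ by the
isoperimetric inequality, so that constants are absorbed by multiples of $P$.

Let $F$ be a quasiconformal mapping of $\C$ with $\mu_F=0$ off $W$, such that
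on $W$ the coefficient $\mu_F$ is a nonnegative multiple of $\mu_\Phi$ and
$K_F=\min\{K,K_\Phi\}$. Then $F$ is $k$-quasiconformal. We normalize it so that
$G:=F\circ\Phi^{-1}$ is $z+\mathrm O(1/z)$ at infinity. Since $F$ and $\Phi$
stretch most in the same direction, $K_G\circ\Phi=K_\Phi/K_F$, which on $W$ is
at most $1+K_\Phi/K$. By (c) and a change of variables,
\begin{equation}
\int_BK_G\diff A\le\area B+\frac{2S+P}K+CP\le\frac{2S}K+CP.
\label{eq-KG}
\end{equation}

The mappings $g_j:=F\circ\psi_j=G\circ\phi_j$ are conformal on $\D$. Put
$r_j:=|g_j'(0)|$ and $\chi:=\sum_{j<n}m_j'\log(1/r_j)$. We have
$J_{\phi_j}\le C\ell_j^2$, and Koebe's estimate gives
$|g_j'(z)|\le2r_j(1-|z|)^{-3}$. Together with Jensen's inequality, this yields
\[
\int_{\Omega_j'}\log\frac1{J_G}\diff A
=\int_\D J_{\phi_j}\log\frac{J_{\phi_j}}{|g_j'|^2}\diff A
\ge m_j'\log\frac{m_j'}{\pi r_j^2}-C\ell_j^2.
\]
We sum over $j$, and use Lemma \ref{lem-logJ} and \eqref{eq-KG}:
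\begin{equation}
\chi\le H'+\frac SK+CP.
\label{eq-chi1}
\end{equation}

The disks $\D(g_j(0),r_j/4)\subset g_j(\D)$ are disjoint, lie in $F(\D)$, and
are centered on $F(\R)$. Moreover, $F(\D(0,2))\subset G(B)\subset
\D(0,C\sqrt P)$. By Jensen's inequality and Lemma \ref{lem-packing},
\begin{equation}
2H'-\delta\chi=\sum_{j<n}m_j'\log\frac{r_j^\delta}{m_j'}
\le\log\sum_{j<n}r_j^\delta\le C_{k,\delta}P.
\label{eq-chi2}
\end{equation}
From \eqref{eq-chi1} and \eqref{eq-chi2} we get
$K(2/\delta-1)H'\le S+\Lambda P$, where $\Lambda$ depends only on $k$ and
$\delta$. This inequality is invariant under scaling, and we may let
$H'\to H$. As the maze was arbitrary, $K(2/\delta-1)\le\str$. It remains to let
$\delta\to D(k)$.
\end{proof}

\section{From quasicircles to mazes}
\label{sec-above}

\subsection{Trees in domains of small area}
The next lemma is an embedded form of Gromov's tree approximation \cite{Gro}.

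\begin{lem}
\label{lem-tree}
Let $U$ be a closed polygonal disk of area at most $a$, with inner metric $d$,
and let $q_0,\ldots,q_N\in U$. There is a polygonal tree $T\subset U$ which
contains these points, has all its leaves among them, and whose path metric
satisfies $d_T\le d+C_N\sqrt a$ on $T\times T$.
\end{lem}

\begin{proof}
Consider a geodesic triangle in $U$. Suppose that a point $x$ on the side
$[u,v]$ has distance $r$ from the union of the other two sides. The mapping
\[
z\mapsto(s,t):=\big(d(z,u)-d(x,u),\,d(z,x)\big)
\]
has Jacobian at most $1$ in modulus. It sends $[u,v]$ into the graph $t=|s|$,
running from $s\le-r$ to $s\ge r$, and it sends the other two sides into
$\{t\ge r\}$. So the image of the triangle winds once around each point of
$\{|s|<t<r\}$. Since $U$ is simply connected, its image covers this set, and
hence $r^2\le a$.

Thus all triangles are $\sqrt a$-slim. By \cite[Section III.H.1]{BH}, the
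Gromov product $(x|y)_v:=\frac12(d(x,v)+d(y,v)-d(x,y))$ satisfies
\begin{equation}
(x|z)_v\ge\min\{(x|y)_v,(y|z)_v\}-\kappa,\qquad\kappa:=C\sqrt a.
\label{eq-gromov}
\end{equation}

We add the points one at a time. Suppose that $d_T\le d+\epsilon$ on the tree
$T$ built so far. Join the next point to a nearest point $v\in T$ by a geodesic
$\Gamma$. It is polygonal and meets $T$ only at $v$. Let $x\in\Gamma$, $y\in T$,
and $t:=(x|y)_v$. Choose $x'\in\Gamma$ with $d(v,x')=t$, and $y'$ on the tree
path from $v$ to $y$ with $d_T(v,y')=t$. Then $(x'|x)_v=t$ and
$(y|y')_v\ge t-\epsilon$. Two applications of \eqref{eq-gromov} give
$(x'|y')_v\ge t-\epsilon-2\kappa$, so that $d(x',y')\le2\epsilon+4\kappa$. But
the distance from $x'$ to $T$ is $t$, whence $t\le2\epsilon+4\kappa$. The path
from $x$ to $y$ in $T\cup\Gamma$ therefore has length at most
\[
d(x,v)+d(v,y)+\epsilon\le d(x,y)+5\epsilon+8\kappa.
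\]
The lemma follows after $N$ steps.
\end{proof}

\subsection{The fundamental local estimate}
We write $Q(x,y):=[x,x+y]\times[-y,y]$. In the next proposition it is essential
that $\Lambda$ does not depend on $N$.

\begin{prop}
\label{prop-local}
For $0<\sigma<\str$, there are constants $\Lambda=\Lambda(\sigma)$ and
$A_N=A_N(\sigma)$, $N\ge2$, with the following property. Let $F$ be a smooth
sense-preserving diffeomorphism on a neighborhood of $Q=Q(x,Ny)$, and put
\[
Q_j:=Q(x+(j-1)y,y),\qquad W:=Q\setminus\bigcup_{j=1}^NQ_j,\qquad
m_j:=\area F(Q_j),\qquad m:=\sum_{j=1}^Nm_j,
\]
\[
a:=\area F(W),\qquad b:=|F(\partial Q)|^2+\sum_{j=1}^N|F(\partial Q_j)|^2.
\]
Then
\[
\sigma\sum_{j=1}^Nm_j\log\frac m{m_j}\le\int_W|DF|^2\diff A+\Lambda b+A_Na.
\]
\end{prop}

\begin{proof}
We may take $x=0$ and $y=1$. We may also assume that $F$ is piecewise affine,
since its affine interpolants on fine regular triangulations are injective and
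all the quantities converge.
\medskip

\noindent{\sc Step 1}: \emph{The maze.}
Let $W_+:=[0,N]\times[1,N]$, let $W_-$ be its mirror image, and put
$U_\pm:=F(W_\pm)$. Lemma \ref{lem-tree} gives trees $T_\pm^\circ\subset U_\pm$
through the points $q_j^\pm:=F(j\pm\imag)$, $0\le j\le N$, with additive error
$\epsilon:=C_N\sqrt a$. If we attach the arcs $F([j,j\pm\imag])$, we get a maze
with leaves $F(0),\ldots,F(N)$, in this cyclic order.

Its $j$-th bounded cell contains the interior of $F(Q_j)$ and has perimeter at
most $|F(\partial Q_j)|+2\epsilon$. Its unbounded cell has perimeter at most
$|F(\partial Q)|+2\epsilon$. The expression $\sum m_j\log(m/m_j)$ increases in
each $m_j$, so
\begin{equation}
2H\ge\sum_jm_j\log\frac m{m_j},\qquad P\le2b+C_Na.
\label{eq-HP}
\end{equation}

An edge in one of the attached arcs splits off a single leaf, and is never
linked. Take the points $q_j^\pm$ and the branch points as the vertices of
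$T_\pm^\circ$. Each tree then has at most $2N$ edges. Each edge lies on the path
between two consecutive points $q_j^\pm$, and so has length at most
$\sqrt b+\epsilon$. With $|e|':=\max\{|e|-\epsilon,0\}$, it follows that
\begin{equation}
S\le\sum_{e,f\ \mathrm{linked}}|e|'|f|'+8N^2\epsilon(\sqrt b+\epsilon)
\le\sum_{e,f\ \mathrm{linked}}|e|'|f|'+b+C_Na.
\label{eq-short}
\end{equation}

\noindent{\sc Step 2}: \emph{Projection onto the trees.}
Let $T_+'$ be the metric tree obtained from $T_+^\circ$ by giving each edge the
length $|e|'$. In $T_+'$, the distances between the vertices $q_j^+$ are at most
their inner distances in $U_+$. Finite metric trees are injective metric spaces
\cite{Kirk}, that is, $1$-Lipschitz mappings into them extend with the same
constant. So there is a $1$-Lipschitz mapping $\pi:U_+\to T_+'$ which sends
each $q_j^+$ to the corresponding vertex.

Let $u_e:W_+\to[0,|e|']$ be $\pi\circ F$ followed by the nearest point
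projection onto the edge $e$. Distance in $T_+'$ is the sum of the distances
between these projections. So along any curve, the variations of the $u_e$ sum
to at most the length of its image under $F$. At each point at most one $u_e$
takes a value other than $0$ or $|e|'$, so that $\sum_e|\nabla u_e|\le|DF|$
almost everywhere. In the same way, using $F(\bar z)$, we define functions
$v_f$ on $W_+$ for the edges $f$ of $T_-^\circ$.
\medskip

\noindent{\sc Step 3}: \emph{Stokes' formula.}
The points $j+\imag$ cut $\partial W_+$ into $N+1$ arcs $\Gamma$. The mapping
$(u_e,v_f)$ sends these points to corners of $[0,|e|']\times[0,|f|']$. If $e$
and $f$ are linked, the four classes of leaves form four consecutive blocks,
which go to the four corners in cyclic order. The closed polygon through the
image points then encloses the signed area $\pm|e|'|f|'$. Replacing the image
of $\Gamma$ by its chord changes $\int_\Gamma u_e\diff v_f$ by at most
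$2\int_\Gamma|\mathrm du_e|\int_\Gamma|\mathrm dv_f|$. By Stokes' formula,
\[
|e|'|f|'\le\int_{W_+}|\nabla u_e||\nabla v_f|\diff A
+2\sum_\Gamma\int_\Gamma|\mathrm du_e|\int_\Gamma|\mathrm dv_f|.
\]
We sum over the linked pairs and use Step 2:
\[
\sum_{e,f\ \mathrm{linked}}|e|'|f|'\le\int_{W_+}|DF(z)|\,|DF(\bar z)|\diff A(z)+b
\le\frac12\int_W|DF|^2\diff A+b.
\]
By \eqref{eq-defs}, there is $\Lambda_0=\Lambda_0(\sigma)$ such that
$\sigma H\le S+\Lambda_0P$ for every maze. The assertion now follows from
\eqref{eq-HP} and \eqref{eq-short}, with $\Lambda=4+4\Lambda_0$.
\end{proof}

\subsection{The global estimate from above}

\begin{prop}
\label{prop-above}
We have that $\liminf_{k\to1^-}K(2-D(k))\ge2\str$.
\end{prop}

\begin{proof}
Fix $0<\sigma<\str$ and $0<\theta<1$. We will choose first $N$ and then $K$
large. Put
\[
\gamma:=\frac\sigma{K+A_N+\sigma},\qquad\beta:=\theta\gamma,
\]
and assume that $\gamma\le\frac14$. In this proof, $c$ and $C$ may depend on
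$\sigma$, but not on $N$ or $K$.

Let $F$ be $k$-quasiconformal on $\C$ and fix $0$ and $1$. Until Step 4 we
assume that $F$ is a smooth diffeomorphism. The notation $\mathrm O(1)$ stands
for a bound which may depend on $\sigma,\theta,N,K$, but not on $F$. Put
$f(z):=F(\e^{\imag z})$, and for $0<y\le1$,
\[
m(x,y):=\area f(Q(x,y)),\qquad\ell(x,y):=|f(\partial Q(x,y))|.
\]
Since $\gamma K\le\sigma$, the doubling property \eqref{eq-doubling} shows that
\begin{equation}
m(x,y)^{-\gamma}\le C\,m(x',y')^{-\gamma}
\quad\text{if}\quad|x-x'|\le4y,\quad\tfrac12y\le y'\le2y.
\label{eq-slow}
\end{equation}
We introduce the averages
\[
Z(y):=\frac1y\int_0^{2\pi}m(x,y)^{1-\gamma}\diff x,\qquad
V(y):=\frac1y\int_0^{2\pi}m(x,y)^{-\gamma}\ell(x,y)^2\diff x,
\]
the weight $w(x+\imag t):=m(x,|t|)^{-\gamma}$, and the integrals
\[
\mathcal I:=\int_0^1Z(y)y^{\beta-1}\diff y,\qquad
\mathcal L:=\int_{-1}^1\int_0^{2\pi}J_f\,w\,|t|^\beta\diff x\diff t.
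\]
Both integrals are finite, because $F$ is a diffeomorphism. For $y\ge1/N$, the
areas $m(x,y)$ are bounded above and below independently of $F$. Our aim is to
show that $\mathcal I=\mathrm O(1)$.
\medskip

\noindent{\sc Step 1}: \emph{Passing from the scale $Ny$ to the scale $y$.}
Let $Ny\le1$. We use the notation of Proposition \ref{prop-local} for $f$, and
put $M:=m+a=m(x,Ny)$. Since $\int_W|Df|^2\diff A\le Ka$ and
$m\log(M/m)\le a$, the proposition and the choice of $\gamma$ give
\[
\gamma\sum_jm_j\log\frac M{m_j}\le a+C\gamma b.
\]
For $0<p\le1$ we have $p^{1-\gamma}\le p+\gamma p\log(1/p)+3\gamma^2$. With
$p=m_j/M$, we get
\[
\sum_jm_j^{1-\gamma}\le(1+3N\gamma^2)M^{1-\gamma}+C\gamma M^{-\gamma}b.
\]
We integrate in $x$, divide by $Ny$, and use that
$M^{-\gamma}\le m_j^{-\gamma}$:
\begin{equation}
Z(y)\le(1+3N\gamma^2)Z(Ny)+C\gamma\big(V(y)+V(Ny)\big).
\label{eq-step1}
\end{equation}

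\noindent{\sc Step 2}: \emph{The boundary terms.}
By the Cauchy--Schwarz inequality, the squared length of the image of a
horizontal side of $Q(x,y)$ is at most
$y\int_x^{x+y}|Df(s\pm\imag y)|^2\diff s$. For the vertical side over
$s\in\{x,x+y\}$, it is at most
$4y\int_{-y}^y|Df(s+\imag t)|^2(|t|/y)^{1/2}\diff t$. In view of
\eqref{eq-slow} and the monotonicity of $m(x,y)$ in $y$,
\[
V(y)\le Cy\sum_\pm\int_0^{2\pi}(w|Df|^2)(x\pm\imag y)\diff x
+C\int_{-y}^y\int_0^{2\pi}w|Df|^2\Big(\frac{|t|}y\Big)^{1/2}\diff x\diff t.
\]
Since $|Df|^2\le KJ_f$ and $\beta\le\frac14$, it follows that
\begin{equation}
\int_0^1V(y)y^{\beta-1}\diff y\le CK\mathcal L.
\label{eq-VL}
\end{equation}

To estimate $\mathcal L$, we use the above notation with $2$ in place of $N$.
By concavity,
\[
2^{-\gamma}(m_1^{1-\gamma}+m_2^{1-\gamma})\le(M-a)^{1-\gamma}
\le M^{1-\gamma}-\tfrac12M^{-\gamma}a.
\]
After integration in $x$ and another use of \eqref{eq-slow}, this reads
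\[
c\int_{y<|t|<2y}\int_0^{2\pi}J_f\,w\diff x\diff t\le Z(2y)-2^{-\gamma}Z(y),
\qquad0<y\le\tfrac12.
\]
Integrating against $y^{\beta-1}\diff y$, we find that
$c\mathcal L\le(2^{-\beta}-2^{-\gamma})\mathcal I+\mathrm O(1)
\le\gamma\mathcal I+\mathrm O(1)$. As $\gamma K\le\sigma$, \eqref{eq-VL} now
gives
\begin{equation}
\int_0^1V(y)y^{\beta-1}\diff y\le C\mathcal I+\mathrm O(1).
\label{eq-step2}
\end{equation}

\noindent{\sc Step 3}: \emph{Absorption.}
We integrate \eqref{eq-step1} against $y^{\beta-1}\diff y$ over $(0,1/N)$ and
insert \eqref{eq-step2}:
\[
\mathcal I\le\big[(1+3N\gamma^2)N^{-\theta\gamma}+C_1\gamma\big]\mathcal I
+\mathrm O(1),
\]
where $C_1$ depends only on $\sigma$. Fix $N$ with $\theta\log N\ge C_1+1$. The
bracket is then at most $1-\gamma+C_N\gamma^2$, which is less than $1$ for all
large $K$. For such $K$, we conclude that $\mathcal I=\mathrm O(1)$.
\medskip

\noindent{\sc Step 4}: \emph{Counting.}
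Every normalized $k$-quasiconformal mapping is a locally uniform limit of
$k$-quasiconformal diffeomorphisms with the same normalization, and the areas
$m(x,y)$ converge. By Fatou's lemma, $\mathcal I$ is finite for general $F$.
For a dyadic interval $I=[x,x+y]\subset[0,7]$ with $y\le1$, put $m_I:=m(x,y)$.
By doubling,
\begin{equation}
\sum_Im_I^{1-\gamma}|I|^\beta<+\infty.
\label{eq-dyadic}
\end{equation}

Given a small $r>0$, consider the maximal dyadic intervals with $m_I\le r^2$.
Their images cover $F(\Te)$. By \eqref{eq-qs} and \eqref{eq-doubling}, these
images have diameter at most $C_Kr$, and $m_I\ge c_Kr^2$. By
\eqref{eq-dyadic}, the number of such intervals with $|I|>r^{2\sigma}$ is at
most a constant times $r^{-2+2\gamma-2\sigma\beta}$.

Astala's area distortion theorem \cite{A94} states that
$\area F(E)\le C_K(\area E)^{1/K}$ for $E\subset\D(0,3)$. The rectangles of the
remaining intervals have disjoint interiors and lie in the strip
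$|\im z|\le r^{2\sigma}$. So there are at most $C_Kr^{-2+2\sigma/K}$ of them.
As $\gamma\le\sigma/K$, the two counts show that
\[
D(k)\le2-2\gamma(1-\sigma\theta)
\]
for all large $K$. Since $K\gamma\to\sigma$, the assertion follows if we let
$\theta\to0$ and then $\sigma\to\str$.
\end{proof}

\section{The Sierpi\'nski mazes}
\label{sec-sierp}

\subsection{The construction}
Begin with an isosceles right triangle of area $1$. Let its two legs form
$T_+$ and its hypotenuse $T_-$; the leaves are the acute vertices. In each
generation, bisect every triangle by the altitude from the right angle. The
altitude is added to the tree of the hypotenuse, except for a short piece at
the right angle, which is added to the tree of the legs. The point where the two
pieces meet is a new leaf.

After $g$ generations we have a maze whose bounded cells are $2^g$ congruent
triangles, ordered as along Sierpi\'nski's curve. For fixed $g$ we let the
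lengths of the short pieces tend to zero, so their contribution to $S$ can be
ignored. Apart from these pieces, the legs of each triangle belong to one tree
and its hypotenuse to the other. Its two leaves, which we call its \emph{ends},
are at the acute vertices.

\subsection{The estimate of the stretch}

\begin{prop}
\label{prop-sierp}
We have that $\str\le4\sqrt2/(3\log2)$.
\end{prop}

\begin{proof}
We regard $S$ as the product measure of the set of linked pairs of points, and
bisect one triangle at a time. Let the triangle have area $A$ and ends $p,p'$,
and let $q$ be the new leaf. The points of the new altitude split off a single
leaf, so they are not linked at this stage.

An old pair of points can become linked only if $q$ falls in a class that was
empty. But $q$ is in the class of $p$ or of $p'$, unless one point of the pair
lies on a leg of the triangle and the other lies on the half of the hypotenuse
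not adjacent to that leg. For each of the two legs, such pairs have measure
$\sqrt{2A}\cdot\sqrt A=\sqrt2A$.

Call the end $p$ \emph{good} if some leaf is separated from $p$ by every
interior point of the leg at $p$, but by no point of the hypotenuse. Such a leaf
is in the same class as $q$ for all the exceptional pairs which involve the leg
at $p$. So a good end adds nothing to $S$, and any other end adds at most
$\sqrt2A$.

The new leaf $q$ is a good end of both halves. Indeed, in the half with ends $p$
and $q$, the leaf $p'$ has the required property: the leg at $q$ is the
altitude, and the path from $q$ to $p'$ in the other tree avoids the hypotenuse
of this half. Moreover, if $p$ is a good end of a triangle, it is again a good
end two generations later. For the new leg at $p$ is half of the old leg at
$p$, and the new hypotenuse is half of the old hypotenuse.

So an end is good whenever it was created an even number of generations ago. In
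generation $h$, there are $2^{h-i-1}$ leaves of age $i<h$, and each is an end of
two triangles. The two original leaves are ends of one triangle each. The
passage from generation $h$ to $h+1$ thus increases $S$ by at most
\[
\sqrt2\,\bigg(\sum_{i\ \mathrm{odd}}2^{-i}+2^{1-h}\bigg)
=\frac{2\sqrt2}3+2^{3/2-h}.
\]
In generation $g$ we therefore have $S\le\frac23\sqrt2\,g+C$, while
$H=\frac12g\log2$ and $P\le C$. Letting $g\to+\infty$ in \eqref{eq-defs} gives
the assertion.
\end{proof}

\section{Monotonicity and the proofs of the main results}
\label{sec-final}

\subsection{Monotonicity of the ratio}
We use Smirnov's method, and in particular his representation theorem
\cite[Theorem 2]{Sm}: \emph{the image of $\R$ under a $k$-quasiconformal
mapping is also the image of $\R$ under a $k$-quasiconformal mapping whose
Beltrami coefficient satisfies $\mu(\bar z)=-\overline{\mu(z)}$.}

\begin{prop}
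\label{prop-mono}
If $0<k_1<k_2<1$, then $\mathcal R(k_1)\le\mathcal R(k_2)$.
\end{prop}

\begin{proof}
Let $0<\delta<D(k_2)$. After M\"obius changes of variables, we find a
$k_2$-quasiconformal $F$ with antisymmetric coefficient $\mu$, fixing $0$ and
$1$, such that $F([0,1])$ has upper Minkowski dimension greater than $\delta$.
For arbitrarily large $n$, there are then $n$ nonoverlapping intervals
$[a_j,b_j]\subset[0,1]$ with $|F(b_j)-F(a_j)|\ge n^{-1/\delta}$.

For $\lambda\in\D$, let $F_\lambda$ fix $0$ and $1$ and have coefficient
$\lambda\mu/k_2$. Put
\[
r_j(\lambda):=|F_\lambda(b_j)-F_\lambda(a_j)|,\qquad
u_n(\lambda):=\frac2{n\log n}\sum_{j=1}^n\log\frac1{r_j(\lambda)}-1.
\]
The function $u_n$ is harmonic, and $u_n(k_2)\le2/\delta-1$. Antisymmetry gives
$\overline{F_\lambda(\bar z)}=F_{-\bar\lambda}(z)$, so that
$u_n(-\bar\lambda)=u_n(\lambda)$.

Let $|\lambda|\le k<1$ and $\delta'>D(k)$. By \eqref{eq-qs}, the image of the
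disk with diameter $[a_j,b_j]$ contains a disk of radius $c_kr_j(\lambda)$
around the image of its center. Lemma \ref{lem-packing} gives
$\sum_jr_j(\lambda)^{\delta'}\le C_{k,\delta'}$, and by the inequality of
arithmetic and geometric means,
\[
u_n(\lambda)\ge\frac2{\delta'}-1-\frac{C_{k,\delta'}}{\log n}.
\]
By Harnack's principle, a subsequence converges to a harmonic function $u$ on
$\D$ with $u(\lambda)\ge2/D(k)-1>0$ for $|\lambda|\le k$. Since
$u(-\lambda)=u(\bar\lambda)$, the function $u(\lambda)+u(\bar\lambda)$ is even.
It thus equals $2v(\lambda^2)$, where $v$ is positive and harmonic on $\D$.
Harnack's inequality gives
\[
\mathcal R(k_1)\le\frac{1+k_1^2}{1-k_1^2}\,v(k_1^2)
\le\frac{1+k_2^2}{1-k_2^2}\,v(k_2^2)
\le\frac{1+k_2^2}{1-k_2^2}\Big(\frac2\delta-1\Big).
\]
It remains to let $\delta\to D(k_2)$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm-main}]
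The constant $\str$ is finite by Proposition \ref{prop-sierp}. Proposition
\ref{prop-below} gives $K(2-D(k))\le2\str$ for all $k$, and Proposition
\ref{prop-above} gives the reverse inequality in the limit. Finally,
$K(1-k)\to2$ as $k\to1^-$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-allk}]
Monotonicity is Proposition \ref{prop-mono}. The limit at $0$ follows from
$1\le D(k)\le1+k^2$, and the limit at $1$ from Theorem \ref{thm-main}. The
estimate from below is the inequality $\mathcal R(k)\le\str/2$ solved for
$D(k)$. Its constant is optimal because $\str/2$ is the supremum of
$\mathcal R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-bounds}]
The estimate from above is Proposition \ref{prop-sierp}. By \eqref{eq-small},
\[
\mathcal R(k)=1+2\rho_{\mathbb H}k^2+\mathrm o(k^2),\qquad k\to0^+.
\]
Since $\rho_{\mathbb H}>0$, we have $\mathcal R(k)>1$ for some $k$, and then
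$\str\ge2\mathcal R(k)>2$.
\end{proof}

\begin{rem}
The last proof derives a statement about polygonal trees from the positivity of
the zero packing density. Here is a heuristic explanation, which is not used
above. Root $T_+$ near the unbounded cell, and let $E$ be the region drained
through a point $x\in T_+$. The part of $T_-$ linked with $x$ is essentially
$\partial E$. The quantity $H$ is essentially the integral over $z$ of the total
increase of $\log|x-z|$, as $x$ moves from $z$ to the root. When $x$ moves at
unit speed, the rate of this increase, integrated over $z\in E$, is at most
$\sqrt{\pi\area E}\le\frac12|\partial E|$, with equality only for disks. So
Astala's value $2$ would require almost all drainage basins to be round, on all
scales at once.
\end{rem}

\begin{prob}
Find the value of $\str$. Is it attained by a self-similar sequence of mazes?
\end{prob}

\end{document}
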